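\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\FM}{\mathbb{FM}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[Gamma classes and the McKay equivalence for surfaces]
{Hilbert schemes of projective surfaces:\\
Gamma classes and the McKay equivalence}
\author{Claude}
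\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a nonsingular projective surface. We prove Iritani's
Fourier-Mukai form of the crepant resolution conjecture for
$\Hilb^n(S)$ and $\Sym^n(S)$ in the exceptional curve classes, for all
$S$ and all $n$. In the Gamma integral structures, analytic continuation
of the quantum differential equation to the orbifold point is the McKay
equivalence of Bridgeland, King, Reid, and Haiman. The result holds on
the whole of topological $K$-theory. For arbitrary curve classes, we
reduce the conjecture to the matching of primary invariants. The main
step is a d\'evissage which gives universal formulas for the equivariant
Chern characters of Haiman's polygraphs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
Let $S$ be a nonsingular complex projective surface, and let $n\geq 2$.
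The variety $S^n/\Sigma_n$ has two crepant resolutions: the Hilbert scheme
of points $\Hilb^n(S)$ and the orbifold
$$\Sym^n(S)=[S^n/\Sigma_n]\,.$$
They have been compared in two different ways.

The first comparison is categorical. The reduced fiber product $X_n$ of
$\Hilb^n(S)$ and $S^n$ over $S^n/\Sigma_n$ has projections
$$\Hilb^n(S)\xleftarrow{\ \rho\ }X_n\xrightarrow{\ p\ }S^n\,.$$
By Bridgeland, King, and Reid \cite{bkr} and Haiman \cite{h1}, the functor
$$\FM=Rp_*\,\rho^*:D^b(\Hilb^n(S))\to D^b(\Sym^n(S))$$
is an equivalence.

The second comparison is enumerative. The equivariant Gromov-Witten
theories for the plane $\CC^2$ were matched in \cite{bg,op1,pt1}. For
projective surfaces, the general results concern the \emph{exceptional}
curve classes, those contracted in $S^n/\Sigma_n$. After work of Cheong
\cite{cheong} on toric surfaces and of Li-Li \cite{ll} and Li-Qin
\cite{lq} on simply connected surfaces, Nesterov \cite{nes} matched the
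primary invariants in the exceptional classes for every $S$.

Iritani \cite{i1,i2} conjectured that the two comparisons are one
phenomenon. The Gamma class turns $K$-theory classes into solutions of the
quantum differential equation, and analytic continuation of the solutions
should act as a Fourier-Mukai transformation. Results of this form are
known for toric wall-crossings \cite{cij} and simple flops \cite{ct};
see \cite{bm} for singularities of type $D$. For the Hilbert-Chow morphism,
Pandharipande and Tseng \cite{pt2} proved the equivariant statement for
$\CC^2$, using the connection formula of \cite{op2} and a calculation at
the torus fixed points. We prove the conjecture here for every projective
surface in the exceptional curve classes.

\subsection{Quantum cohomology}
Cohomology has complex coefficients, and $i=\sqrt{-1}$. The sectors of the
inertia stack of $\Sym^n(S)$ are indexed by the partitions $\mu$ of $n$:
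\begin{equation}\label{sectors}
H^*(I\Sym^n(S))=\bigoplus_{\mu}H^*(S^{\ell(\mu)})^{\mathrm{Aut}(\mu)}\,.
\end{equation}
We write $(\mu,\gamma)$ for the class $\gamma$ in the sector $\mu$. Let
$\fq_k(\alpha)$ be the creation operators of Nakajima and Grojnowski
\cite{nak,gro}, and let $v$ be the vacuum. Define $|\mu,\gamma\rangle$,
linearly in $\gamma$, by
$$|\mu,\alpha_1\otimes\cdots\otimes\alpha_\ell\rangle=
\frac{\fq_{\mu_1}(\alpha_1)\cdots\fq_{\mu_\ell}(\alpha_\ell)\,v}
{|\mathrm{Aut}(\mu)|\,\prod_j\mu_j}\,.$$
For $\mathrm{Aut}(\mu)$-invariant $\gamma$, the rule
$$\mathsf{C}\,|\mu,\gamma\rangle=i^{\,n-\ell(\mu)}\,(\mu,\gamma)$$
defines an isometry $\mathsf{C}:H^*(\Hilb^n(S))\to H^*(I\Sym^n(S))$ which
takes degree to age-shifted degree. Let $D=c_1(\cO^{[n]})$, and let $I$ be
the fundamental class of the sector of transpositions. Then
$\mathsf{C}D=-iI$.

Until Section \ref{allclasses}, all invariants are of genus $0$ and of
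exceptional class. On $\Hilb^n(S)$, the bracket
$\langle\ \rangle^{\Hilb}(q)$ is the sum over these classes with weight
$q^{\int D}$. On $\Sym^n(S)$, the bracket $\langle\ \rangle^{\Sym}$ is the
invariant of degree $0$. By \cite[Theorem 3]{nes}, for $m\geq 3$, the series
$\langle a_1,\ldots,a_m\rangle^{\Hilb}(q)$ is a rational function which is
regular at $q=-1$, and\footnote{The factor in \cite{nes} is
$(-i)^{n-\ell(\mu)}$. The choice does not matter in \eqref{nesterov},
because the product of the monodromies of a cover is an even permutation.}
\begin{equation}\label{nesterov}
\langle a_1,\ldots,a_m\rangle^{\Hilb}(-1)
=\langle \mathsf{C}a_1,\ldots,\mathsf{C}a_m\rangle^{\Sym}\,.
\end{equation}

On either side, let $\star$ be the quantum product at a formal cohomology
class $\tau$. Define the operator $\mathsf{S}$ by
$$(\mathsf{S}a,b)=(a,b)+\sum_{m\geq 0}\frac{1}{m!}
\Big\langle \frac{a}{-z-\psi},b,\underbrace{\tau,\ldots,\tau}_{m}
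\Big\rangle\,,$$
with unstable terms omitted. The topological recursion relations and the
divisor equation give
\begin{equation}\label{qde}
z\,\partial_\phi\mathsf{S}=-\phi\star\mathsf{S}\,,\qquad
zq\,\partial_q\mathsf{S}^{\Hilb}
=-D\star\mathsf{S}^{\Hilb}+\mathsf{S}^{\Hilb}D\,.
\end{equation}
Hence $\mathsf{S}^{\Hilb}(q,\tau)\,q^{-D/z}$ and $\mathsf{S}^{\Sym}(\tau)$
are fundamental solutions of the quantum differential equations.

At $\tau=0$, the operator $D\star$ has no poles on $[-1,0]$, see
Proposition \ref{divisor}. We continue the first solution along the
negative real axis, with $\arg q=-\pi$, and define
\begin{equation}\label{defU}
\mathsf{U}(z)=\mathsf{C}\;\mathsf{S}^{\Hilb}(-1,0)\;e^{\pi iD/z}\,.
\end{equation}

\subsection{The McKay equivalence}
Let $K^*$ denote topological $K$-theory, with
$K^*(\Sym^n(S))=K^*_{\Sigma_n}(S^n)$. The kernel of the McKay equivalence
induces an isomorphism
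$$\FM:K^*(\Hilb^n(S))\to K^*(\Sym^n(S))\,.$$

If $g$ is an automorphism of finite order of a manifold $Y$ and $E$ is a
$g$-equivariant class, we decompose $E|_{Y^g}$ into eigenclasses $E_\zeta$
and set
$$\ch_g(E)=\sum_\zeta \zeta\,\ch(E_\zeta)\in H^*(Y^g)\,.$$
The Chern character of a class on $\Sym^n(S)$ has component $\ch_\sigma$ in
the sector of $\sigma$. On both sides, let
$$\Ch=(2\pi i)^{\deg_0/2}\,\ch\,,$$
where $\deg_0$ is the real degree without age shift and a square root of
$2\pi i$ is fixed.

The Gamma class $\Gamma_{\Hilb}$ is the product of $\Gamma(1+x)$ over the
Chern roots $x$ of the tangent bundle. The component of $\Gamma_{\Sym}$ in
the sector $\mu$ is
\begin{equation}\label{gammasym}
\prod_{j=1}^{\ell(\mu)}\ \prod_{l=0}^{\mu_j-1}
\Gamma\Big(1-\frac{l}{\mu_j}+x_j\Big)\,
\Gamma\Big(1-\frac{l}{\mu_j}+y_j\Big)\,,
\end{equation}
where $x_j,y_j$ are the Chern roots of the $j$th factor of
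$S^{\ell(\mu)}$. Iritani's integral structure \cite{i1} is given on both
sides by
$$\Psi(E)=z^{\,n-\deg/2}\,z^{c_1}\big(\Gamma\cdot\Ch(E)\big)\,.$$
Here, $\deg$ is the age-shifted real degree, $c_1$ is the first Chern class
of the target, and products are taken sector by sector.\footnote{The
involution of the inertia stack acts trivially on \eqref{sectors}, so we
omit it.} The values of $\Psi$ lie in the cohomology with coefficients in
$\CC[z^{\pm1/2},\log z]$, which we denote by $\mathcal{H}^{\Hilb}$ and
$\mathcal{H}^{\Sym}$.

\begin{thm}\label{main}
For every nonsingular projective surface $S$ and every $n\geq2$, the square
$$\xymatrix{
K^*(\Hilb^n(S))\ar[r]^{\FM}\ar[d]_{\Psi^{\Hilb}} &
K^*(\Sym^n(S))\ar[d]^{\Psi^{\Sym}}\\
\mathcal{H}^{\Hilb}\ar[r]^{\mathsf{U}(z)} & \mathcal{H}^{\Sym}}$$
commutes. Moreover, for every $E\in K^*(\Hilb^n(S))$,
\begin{equation}\label{flat}
\mathsf{C}\;\mathsf{S}^{\Hilb}(q,\tau)\,q^{-D/z}\,\Psi^{\Hilb}(E)
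\Big|_{\log q=-\pi i}
=\mathsf{S}^{\Sym}(\mathsf{C}\tau)\,\Psi^{\Sym}(\FM(E))\,.
\end{equation}
\end{thm}

The surface may have odd cohomology, and $E$ need not be algebraic. The
operator $\mathsf{U}(z)$ is computed by iterated integrals in Section
\ref{solution}. When $c_1(S)=0$, it is just $\mathsf{C}\,e^{\pi iD/z}$.

\subsection{Arbitrary curve classes}\label{allclasses}
A curve in either resolution sweeps out a cycle on $S$, of numerical class
$\beta$. The exceptional classes are those with $\beta=0$. In the full
genus $0$ theories, we use the weight $Q^\beta q^{\int D}$ on $\Hilb^n(S)$
and the weight $Q^\beta$ on $\Sym^n(S)$.

We say that the \emph{primary correspondence} holds if, for every $\beta$
and every $m\geq3$, the $Q^\beta$-coefficient of
$\langle a_1,\ldots,a_m\rangle^{\Hilb}$ is rational in $q$, is regular at
$q=-1$, and satisfies \eqref{nesterov}. This is the conjecture of Bryan and
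Graber \cite{bg} in the form expected for the Hilbert-Chow morphism. We do
not prove it for $\beta\neq0$. We prove that nothing further is needed for
Iritani's conjecture.

\begin{thm}\label{full}
If the primary correspondence holds for $S$ and $n$, then \eqref{flat}
holds for the fundamental solutions of the full genus $0$ theories.
\end{thm}

The hypothesis is satisfied whenever the invariants with $\beta\neq0$
vanish on both sides. So the conjecture holds in all curve classes for $K3$
and abelian surfaces, by the holomorphic symplectic form. It also holds in
all classes for surfaces containing no curve of gonality at most $n$, since
$S^n/\Sigma_n$ then contains no rational curves.

\subsection{Plan of the proof}
We evaluate the two paths in Theorem \ref{main} on tautological classes and
show that the answers are given by formulas in diagonals and Chern classes
which do not depend on $S$. Such formulas can be tested equivariantly on
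disjoint unions of planes, where the theorem of \cite{pt2} applies.

Universality arguments for Hilbert schemes go back to
\cite{lehn,egl,lqw}, see also \cite{bn}, and the proof of \eqref{nesterov}
in \cite{nes} is a reduction to the plane by other means. The universality
of $\Gamma_{\Hilb}$ (Section 1) and of $\mathsf{U}$ (Section 2) follows
these lines. The new point is the McKay equivalence. By results of Haiman
\cite{h2} and Scala \cite{scala}, it takes tautological kernels to
structure sheaves of polygraphs, which are very singular unions of
diagonals. We treat them in Section 3 by letting jets of coordinate changes
act on fibers, as in the theory of natural bundles \cite{palais}.

\section{Universal classes}

\subsection{Test surfaces}
Let $S_N$ be the disjoint union of $N$ copies of $\CC^2$. The torus
$\T=(\CC^*)^{2N}$ acts with independent tangent weights $t_{1,j},t_{2,j}$
on the $j$th copy. By a \emph{test surface}, we mean a nonsingular
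projective surface or one of the $S_N$.

For spaces built from a projective surface, $H$ denotes ordinary
cohomology. For spaces built from $S_N$, it denotes $\T$-equivariant
cohomology with all nonzero homogeneous polynomials in the weights
inverted. We then allow infinite sums of terms of increasing degree and
define integrals by localization. The K\"unneth formula and the Nakajima
decomposition hold in both cases.

Let $J$ be a finite set. A set partition $\pi$ of $J$ determines a diagonal
$\Delta_\pi:S^\pi\to S^J$. Let
$$\kappa_{ab}=\int_S c_1(S)^a\,c_2(S)^b\,,$$
of complex degree $a+2b-2$.

\begin{defn}
A family of classes in $H(S^J)$, one for each test surface, is
\emph{universal} if its degrees are bounded below and its part of each
degree has the form
\begin{equation}\label{normal}
\sum_\pi \Delta_{\pi*}\,P_\pi\,,
\end{equation}
where $P_\pi$ is a homogeneous polynomial, independent of $S$, in the
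$\kappa_{ab}$ and the Chern classes of the factors of $S^\pi$.
\end{defn}

The self-intersection of the diagonal of $S\times S$ is $c_2(S)$. Universal
classes are therefore closed under products and under pull-back and
push-forward along projections and diagonals.

\begin{lem}\label{test}
A universal class which vanishes for every $S_N$ vanishes for every
projective surface.
\end{lem}

\begin{proof}
We show that all the polynomials in \eqref{normal} are zero. If not, choose
$\pi=\{B_1,\ldots,B_r\}$ with $P_\pi\neq0$ and $r$ maximal. Restrict
\eqref{normal} to the component of $S_N^J$ on which the coordinates in
$B_j$ lie in the $j$th plane. Only refinements of $\pi$ meet this
component, so only $\pi$ contributes. Push-forward by $\Delta_\pi$ is
multiplication by a nonzero Euler class. With $u_j=t_{1,j}+t_{2,j}$ and
$v_j=t_{1,j}t_{2,j}$, we find that $P_\pi$ vanishes on
\begin{equation}\label{values}
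u_1,v_1,\ldots,u_r,v_r\,,\qquad
\kappa_{ab}=\sum_{j=1}^N u_j^a\,v_j^{b-1}\,.
\end{equation}

Suppose $P_\pi$ involves $L$ variables $\kappa_{ab}$ besides
$\kappa_{01}=N$. The corresponding monomials $u^av^{b-1}$ are distinct and
nonconstant. They define a map to $\CC^L$ whose image lies in no affine
hyperplane, so the images of its differentials span $\CC^L$. The sum of $L$
independent copies of the map is therefore dominant. For $N\geq r+L$, the
functions \eqref{values} which occur in $P_\pi$, other than $\kappa_{01}$,
are thus algebraically independent. Hence $P_\pi$ becomes zero on setting
$\kappa_{01}=N$ for all large $N$, a contradiction.
\end{proof}

A class on $I\Sym^n(S)\times S^J$ is called universal if its components on
the products $S^{\ell(\mu)}\times S^J$ are universal. We transport the
notion to $\Hilb^n(S)\times S^J$ by $\mathsf{C}$. An \emph{operator} is
universal if, after extension by the identity on any $S^J$, it takes
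universal classes to universal classes.

The K\"unneth components of the universal classes obtained by applying
$\fq_{\mu_1}\cdots\fq_{\mu_\ell}$ to the diagonal of $S^\ell\times S^\ell$
span $H(\Hilb^n(S))$. So Lemma \ref{test} holds for universal operators as
well.

\subsection{Tautological classes}
Multiplication by $D$ is determined by $Dv=0$ and by Lehn's formulas
\cite{lehn},
\begin{align}
[[D,\fq_k(\alpha)],\fq_l(\alpha')]&=-kl\,\fq_{k+l}(\alpha\alpha')\,,
\label{join}\\
D\,\fq_k(\alpha)v&=\frac k2\sum_{\substack{a+b=k\\ a,b>0}}
\fq_a\fq_b(\Delta_*\alpha)v-\binom k2\fq_k(c_1(S)\alpha)v\,.\notag
\end{align}
The same formulas hold equivariantly for the plane \cite{op1}, and hence
for $S_N$. So $D$ is a universal operator.

Let $\cZ\subset\Hilb^n(S)\times S$ be the universal subscheme. The next
result is essentially contained in \cite{lehn,lqw}. We give the argument to
show that it is uniform over all test surfaces.

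\begin{lem}\label{taut}
The operator
$$\mathfrak{G}:H(\Hilb^n(S))\to H(\Hilb^n(S)\times S)$$
of multiplication by $\ch(\cO_\cZ)$ is universal. Multiplication by
$\Gamma_{\Hilb}$ is also universal.
\end{lem}

\begin{proof}
On the product of $S$ with the nested Hilbert scheme of lengths $n$ and
$n+1$, there is an exact sequence
$$0\to\mathcal{L}\otimes\cO_\Delta\to\cO_{\cZ_{n+1}}\to\cO_{\cZ_n}\to0\,.$$
Here $\cO_\Delta$ is pulled back from $S\times S$ by the residual point,
and $c_1(\mathcal{L})$ is the difference of the two classes $D$. Therefore
\begin{equation}\label{comm}
[\mathfrak{G},\fq_1(\alpha)]
=\big(e^{\mathrm{ad}D}(\fq_1)\otimes\id\big)
\big(\Delta_*(\alpha\,\td(S)^{-1})\big)\,.
\end{equation}
By \eqref{join}, each $\fq_k(\alpha)$ is a multiple of an iterated
commutator of $[D,\fq_1(1)]$ with $\fq_1(\alpha)$. So a universal class is
a combination of words in $D$ and $\fq_1$, with universal arguments,
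applied to $v$. The operator $\mathfrak{G}$ commutes with $D$ and
annihilates $v$. Moving it to the right by \eqref{comm} produces words of
the same kind, finitely many in each degree. The first claim follows.

In $K$-theory, the tangent bundle of $\Hilb^n(S)$ is the push-forward along
$S$ of
$$\cO_\cZ+\cO_\cZ^\vee-\cO_\cZ^\vee\cdot\cO_\cZ\,,$$
see \cite[Proposition 2.2]{egl}. For the plane, this is the usual formula
for the tangent character. By Riemann-Roch and the first claim,
multiplication by each $\ch_k$ of the tangent bundle is universal. In every
degree, $\Gamma_{\Hilb}$ is a fixed polynomial in these classes.
\end{proof}

\section{The quantum differential equation}

\subsection{Multiplication by the divisor}
Define a universal operator $\mathsf{N}_k$ by
$$\mathsf{N}_k\,|\mu,\gamma\rangle
=\Big|\,\mu,\ \gamma\cdot\sum_{j:\,\mu_j=k}\mathrm{pr}_j^*c_1(S)
\Big\rangle\,.$$
For every test surface, let
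\begin{equation}\label{defM}
\mathsf{M}(q)=D+\sum_{k=2}^n
\left(\frac{k^2(-q)^k}{(-q)^k-1}-\frac{kq}{1+q}\right)\mathsf{N}_k\,.
\end{equation}
The coefficient of $\mathsf{N}_k$ vanishes at $q=0$ and is regular on
$[-1,0]$.

The following result is due to Okounkov and Pandharipande \cite{op1} for
the plane and to Li and Li \cite{ll} for simply connected surfaces. We
deduce the general case from \eqref{nesterov}.

\begin{prop}\label{divisor}
For every projective surface, $D\star=\mathsf{M}(q)$ at $\tau=0$.
\end{prop}

\begin{proof}
For $m\geq1$ and any test surface, define $\mathsf{B}_m$ by
$$(\mathsf{B}_m a,b)
=\langle a,b,\underbrace{I,\ldots,I}_{m}\rangle^{\Sym}\,.$$
A twisted stable map of degree $0$ to $\Sym^n(S)$ is an admissible cover of
degree $n$ with a locally constant map from the cover to $S$. After
labelling the connected components of the cover, the moduli space is a
disjoint union of products $\overline{\mathcal{A}}\times S^c$. The space of
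covers $\overline{\mathcal{A}}$ has dimension $m-1$ and does not depend on
$S$. The virtual class is
$$\prod_{e=1}^c c_{\mathrm{top}}(\mathbb{E}_e^\vee\otimes
\mathrm{pr}_e^*T_S)\,,$$
where $\mathbb{E}_e$ is the Hodge bundle of the $e$th component. The
evaluation maps factor through diagonals of $S^c$. Integrating over
$\overline{\mathcal{A}}$ shows that $\mathsf{B}_m$ is universal.

Suppose $m_e$ of the $m$ simple ramification points lie on the $e$th
component. If $m_e=0$, the component has genus $0$. Otherwise
$\mathbb{E}_e$ is pulled back from a space of covers with $m_e+2$ branch
points, of dimension $m_e-1$. So the integral over
$\overline{\mathcal{A}}$ vanishes unless all $m$ points lie on a single
component. For $S_N$, that component maps to one of the planes. The part of
the cover which maps to the other planes is branched over just two points,
and the automorphism-weighted count of such covers is the orbifold
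pairing. Under the decomposition
$$\Sym^n(S_N)=\coprod_{n_1+\cdots+n_N=n}\ \prod_{j=1}^N\Sym^{n_j}(\CC^2)\,,$$
the operator $\mathsf{B}_m$ is therefore the sum of the operators
$\mathsf{B}_m$ of the factors. By \eqref{defM}, $\mathsf{M}(q)$ has the same
property.

Consider the following identity between universal operators:
\begin{equation}\label{taylor}
(q\partial_q)^{m-1}\mathsf{M}(q)\big|_{q=-1}
=(-i)^m\,\mathsf{C}^{-1}\mathsf{B}_m\mathsf{C}\,.
\end{equation}
For $\CC^2$, it is the genus $0$ crepant resolution correspondence
\cite{bg} combined with \cite{op1}. By additivity, it holds for all $S_N$.
By Lemma \ref{test}, it holds for projective $S$.

By \eqref{nesterov} and the divisor equation, $D\star$ also satisfies
\eqref{taylor} for all $m$. So the rational functions $D\star$ and
$\mathsf{M}(q)$ have the same Taylor series at $q=-1$.
\end{proof}

\subsection{The solution}\label{solution}
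By \eqref{qde} and Proposition \ref{divisor}, we have
$\mathsf{S}^{\Hilb}(q,0)=\sum_{j\geq0}\mathsf{S}_j(q)z^{-j}$ with
\begin{equation}\label{iterate}
\mathsf{S}_0=\id\,,\qquad
\mathsf{S}_{j+1}(q)=\int_0^q
\big(\mathsf{S}_j(s)\,D-\mathsf{M}(s)\,\mathsf{S}_j(s)\big)\frac{ds}{s}\,.
\end{equation}
The integrands are regular on $[-1,0]$. We use \eqref{iterate} and
\eqref{defU} to define $\mathsf{U}(z)$ for all test surfaces, and we write
$\mathsf{U}=\mathsf{U}(1)$.

\begin{lem}\label{Uuniv}
The operator $\mathsf{U}$ is universal. For projective $S$,
$$\mathsf{U}(z)\,z^{\,n-\deg/2}z^{c_1}=z^{\,n-\deg/2}z^{c_1}\,\mathsf{U}\,.$$
\end{lem}

\begin{proof}
By \eqref{iterate}, the coefficient of $z^{-j}$ in
$\mathsf{C}^{-1}\mathsf{U}(z)$ is a noncommutative polynomial in
$D,\mathsf{N}_2,\ldots,\mathsf{N}_n$ which is homogeneous of degree $j$ and
independent of $S$. So $\mathsf{U}$ is universal. Each of these operators
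raises the real degree by $2$, hence
$\mathsf{U}(z)z^{-\deg/2}=z^{-\deg/2}\mathsf{U}$.

On both resolutions, $c_1$ is pulled back from $S^n/\Sigma_n$. It acts on
the component $\mu$ as multiplication by
$\sum_j\mu_j\,\mathrm{pr}_j^*c_1(S)$. So $c_1$ commutes with $\mathsf{C}$,
with $D$, and with every $\mathsf{N}_k$.
\end{proof}

\subsection{Planes}
We will use the theorem of Pandharipande and Tseng in the following
form.\footnote{Our $\mathsf{U}(z)$ is $\mathsf{C}\mathsf{K}|_{z\mapsto-z}$
in the notation of \cite{pt2}, and we have set $z=1$. The branch of
$\log q$ at $q=-1$ is implicit there. It is fixed by the case $E=\cO$: in
lowest degree, the coefficient of $I$ is $i\log q$ on the left side of
\eqref{key} and $\Gamma(1/2)^2=\pi$ on the right.}

\begin{thm}[{\cite[Theorem 4]{pt2}}]\label{plane}
For every torus equivariant $K$-theory class $E$ on $\Hilb^n(\CC^2)$,
\begin{equation}\label{key}
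\mathsf{U}\big(\Gamma_{\Hilb}\cdot\Ch(E)\big)
=\Gamma_{\Sym}\cdot\Ch(\FM(E))\,.
\end{equation}
\end{thm}

Equation \eqref{key} then holds for every $S_N$. Indeed, a component of
$\Hilb^n(S_N)$ is a product $\prod_j\Hilb^{n_j}(\CC^2)$, whose equivariant
$K$-theory is spanned by exterior products. The Gamma classes, $\mathsf{C}$,
and $\FM$ are exterior products. Since $D$ and $\mathsf{M}(q)$ are sums over
the factors, $\mathsf{U}$ is the tensor product of the operators
$\mathsf{U}$ of the factors. For factors with $n_j\leq1$, equation
\eqref{key} is trivial.

\section{Polygraphs}

\subsection{Natural sheaves}
In this section, $S$ also runs over all complex manifolds of dimension $2$,
not necessarily compact or connected.

A \emph{natural sheaf} on a finite set $J$ assigns to each such $S$ a
coherent analytic sheaf $\cF_S$ on $S^J$, and to each open embedding
$f:S'\to S$ an isomorphism
$$(f^J)^*\cF_S\cong\cF_{S'}\,,$$
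compatibly with composition. Natural sheaves form an abelian category. An
algebraic representation $W$ of $\GL_2^J$ defines, via the frame bundle of
$S$, a natural vector bundle $W_S$ on $S^J$. We call $W_S$ a
\emph{tensor bundle}.

\begin{defn}
A natural sheaf is \emph{admissible} if it is a subquotient of a tensor
bundle in the category of natural sheaves.
\end{defn}

Subquotients and finite direct sums of admissible sheaves are admissible.
So is the structure sheaf of a reduced union of diagonals. If $W_S$ is a
tensor bundle on $S^\pi$, then $\Delta_{\pi*}W_S$ is admissible: it is a
quotient of the pull-back of $W_S$ along the projection given by a choice
of one element in each block of $\pi$.

On test surfaces, admissible sheaves and the natural maps between them are
algebraic. For projective $S$, this is GAGA. A component of $S_N^J$ is a
vector space contracted to its origin by the scalars in $\T$. The stalk at
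the origin of an invariant subsheaf of a tensor bundle contains the
homogeneous parts of its elements, by the Krull intersection theorem. So
the stalk is generated by polynomials, and these generate the subsheaf
everywhere by invariance. In the same way, an equivariant map of
subquotients takes homogeneous generators to classes of polynomials.

\subsection{D\'evissage}
Let $G$ be a group of permutations of $J$. We consider $G$-equivariant
admissible sheaves, with the equivariant structure natural in $S$. Let
$G_\pi\subset G$ be the stabilizer of a set partition $\pi$. An algebraic
representation $W$ of $\GL_2^\pi\rtimes G_\pi$ defines such a sheaf,
$$\mathcal{B}(\pi,W)=\mathrm{Ind}_{G_\pi}^G\,\Delta_{\pi*}W_S\,.$$

\begin{prop}\label{devissage}
The Grothendieck group of $G$-equivariant admissible sheaves is generated
by the classes of the $\mathcal{B}(\pi,W)$.
\end{prop}

\begin{proof}
Let $S^\pi_\circ\subset S^\pi$ be the locus of distinct points. These loci
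stratify $S^J$. Two points of the stratum $\pi$, on any two surfaces, have
neighborhoods which are identified by open embeddings of a disjoint union
of balls. Hence the support of an admissible sheaf $\cF$ is a union of
strata, indexed by a set of partitions which does not depend on $S$. We use
induction on this set.

Let $\mathcal{I}$ be the ideal of the reduced support. As there are only
finitely many types of points, one power of $\mathcal{I}$ annihilates
$\cF_S$ for all $S$. After filtering by the subsheaves $\mathcal{I}^r\cF$,
we may assume $\mathcal{I}\cF=0$. Choose a partition $\pi$ in the support
with the largest number of blocks. Near $S^\pi_\circ$, the reduced support
is $S^\pi_\circ$, and $\cF$ has constant fiber dimension there. So $\cF$
restricts to a vector bundle on $S^\pi_\circ$. We use a second induction on
its rank.

\smallskip
\noindent\emph{Step 1: the fiber.}
Let $A$ be the disjoint union of planes indexed by the blocks of $\pi$.
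Let $x\in A^\pi_\circ$ be the point given by their origins, and let $F$ be
the fiber of $\cF_A$ at $x$. Write $\mathrm{Aut}(\CC^2,0)$ for the group of
germs of biholomorphisms fixing $0$. The group
$$\mathrm{Aut}(\CC^2,0)^\pi\rtimes G_\pi$$
acts on $F$, where $G_\pi$ permutes the factors of $A^J$ and the planes of
$A$ simultaneously.

Write $\cF_A=\cF'/\cF''$ with $\cF''\subset\cF'\subset V$ for a tensor
bundle $V$. By the Artin-Rees lemma, for large $r$,
$$F=\cF'_x\big/(\cF''_x+\mathfrak{m}_x\cF'_x)$$
is a subquotient of $V_x/\mathfrak{m}_x^rV_x$. So the germs act on $F$
through an algebraic representation of a group of jets of finite order.

Choose an irreducible quotient $F\to W$ for the action of the semidirect
product. The jets with trivial linear part form a normal unipotent
subgroup, which must act trivially on $W$. Hence $W$ is an algebraic
representation of $\GL_2^\pi\rtimes G_\pi$.

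\smallskip
\noindent\emph{Step 2: a map on the open stratum.}
Let $y\in S^\pi_\circ$. A choice of charts centered at the points of $y$
identifies the fiber of $\cF_S$ at $y$ with $F$, and the fiber of $W_S$ with
$W$. By Step 1, the surjection of fibers given by $F\to W$ does not depend
on the charts. These surjections are natural and $G_\pi$-equivariant.

They also depend holomorphically on $y$. It is enough to check this on the
component of $A^\pi$ containing $x$, where the translations of the planes
act simply transitively. The action of the translations on $\cF_A$ is
algebraic, since $\cF'$ and $\cF''$ are invariant algebraic subsheaves of
$V$. In the resulting trivializations, our map is constant.

\smallskip
\noindent\emph{Step 3: extension.}
The complement of $S^\pi_\circ$ in $S^\pi$ has codimension at least $2$,
and $W_S$ is locally free. By Hartogs' theorem, the map of Step 2 extends
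uniquely to
$$\Delta_\pi^*\cF_S\to W_S\,.$$
By uniqueness, the extension is natural and $G_\pi$-equivariant. Adjunction
gives a map of $G$-equivariant admissible sheaves
$$\varphi:\cF\to\mathcal{B}(\pi,W)$$
which is surjective along all $G$-translates of $S^\pi_\circ$. The cokernel
of $\varphi$ has smaller support than $\cF$. The kernel is annihilated by
$\mathcal{I}$ and has smaller rank along $S^\pi_\circ$. Since
$$[\cF]=[\mathcal{B}(\pi,W)]+[\ker\varphi]-[\mathrm{coker}\,\varphi]\,,$$
the two inductions finish the proof.
\end{proof}

The fixed locus of a permutation $g$ of $J$ is the product $S^{J/g}$
indexed by the cycles of $g$.

\begin{prop}\label{trace}
If $\cF$ is a $g$-equivariant admissible sheaf, then
$\ch_g(\cF_S)\in H(S^{J/g})$ is a universal class.
\end{prop}

\begin{proof}
Let $G$ be generated by $g$. By Proposition \ref{devissage}, we may assume
$\cF=\mathcal{B}(\pi,W)$. If $G_\pi\neq G$, the derived restriction of
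$\cF$ to the fixed locus is induced from a proper subgroup of $G$, and
$\ch_g(\cF)=0$.

If $G_\pi=G$, then $\Delta_\pi$ is a $g$-equivariant embedding. On fixed
loci, it restricts to a diagonal $\delta:S^{\pi/g}\to S^{J/g}$. Over
$S^{\pi/g}$, split the normal bundle of $\Delta_\pi$ into its fixed part
$\mathcal{N}_f$ and its moving part $\mathcal{N}_m$. Equivariant
Riemann-Roch for a closed embedding gives
$$\ch_g(\Delta_{\pi*}W_S)=\delta_*\Big(\ch_g(W_S)\,
\ch_g(\Lambda_{-1}\mathcal{N}_m^\vee)\,\td(\mathcal{N}_f)^{-1}\Big)\,.$$
All eigenbundles which occur on the right are tensor bundles for
representations of $\GL_2^{\pi/g}$ which do not depend on $S$. Their
characteristic classes are fixed power series in the Chern classes of the
factors.
\end{proof}

\subsection{Images of tautological classes}
The \emph{polygraph} is the reduced subscheme
$$P(n,k)=\big\{(x,y)\in S^n\times S^k\ \big|\
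y_j\in\{x_1,\ldots,x_n\}\text{ for all }j\big\}\,.$$
It is a union of diagonals, so $\cO_{P(n,k)}$ is an admissible sheaf,
equivariant for $\Sigma_n\times\Sigma_k$.

Let $\cZ_j\subset\Hilb^n(S)\times S^k$ be the universal subscheme in the
$j$th factor. Since $\cZ$ is flat over $\Hilb^n(S)$, the derived product
$$\mathcal{E}_k=\cO_{\cZ_1}\otimes\cdots\otimes\cO_{\cZ_k}$$
is the structure sheaf of the $k$th fiber power of $\cZ$.

\begin{thm}[{\cite[Theorem 2.1]{h2}, \cite{scala}}]\label{polygraph}
For every nonsingular quasi-projective surface, the natural map
$$\cO_{P(n,k)}\to R(p\times\id)_*(\rho\times\id)^*\mathcal{E}_k$$
is a $\Sigma_n\times\Sigma_k$-equivariant isomorphism.
\end{thm}

Haiman's theorem is the case of the plane. The statement is \'etale local
on $S^n$, which gives the extension to all surfaces used by Scala.

To obtain enough tautological classes, we take traces for $\Sigma_k$ as
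well. For a sequence $\mathbf{r}=(r_1,\ldots,r_l)$ of positive integers,
let
$$E_{\mathbf{r}}=\psi^{r_1}(\cO_{\cZ_1})\cdots\psi^{r_l}(\cO_{\cZ_l})$$
in the $K$-theory of $\Hilb^n(S)\times S^l$, where $\psi^r$ is the Adams
operation. We apply $\FM$ relative to $S^l$.

\begin{prop}\label{FMuniv}
The class $\Ch(\FM(E_{\mathbf{r}}))$ on $I\Sym^n(S)\times S^l$ is universal.
\end{prop}

\begin{proof}
Let $k=\sum_j r_j$, and let $\eta\in\Sigma_k$ have cycle lengths
$r_1,\ldots,r_l$. The fixed locus of $\eta$ in $S^k$ is $S^l$. For a
perfect complex, the trace of an $r$-cycle on the $r$th tensor power is
$\psi^r$, see \cite{atiyah}. Hence $E_{\mathbf{r}}$ is the trace of $\eta$
on the derived restriction of $\mathcal{E}_k$ to $\Hilb^n(S)\times S^l$.

Both restriction in the second factor and the trace of $\eta$ commute with
$\FM$. By Theorem \ref{polygraph}, for every $\sigma\in\Sigma_n$,
$$\ch_\sigma(\FM(E_{\mathbf{r}}))=\ch_{(\sigma,\eta)}(\cO_{P(n,k)})\,.$$
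The right side is universal by Proposition \ref{trace}. Passing from $\ch$
to $\Ch$ only rescales the homogeneous parts.
\end{proof}

\section{Integral structures}

\subsection{Proof of Theorem \ref{main}}
For each $\mathbf{r}$ and each test surface, consider the class
$$\xi_{\mathbf{r}}
=\mathsf{U}\big(\Gamma_{\Hilb}\cdot\Ch(E_{\mathbf{r}})\big)
-\Gamma_{\Sym}\cdot\Ch(\FM(E_{\mathbf{r}}))$$
on $I\Sym^n(S)\times S^l$. We have
\begin{equation}\label{adams}
\Ch(E_{\mathbf{r}})=\prod_{j=1}^l\ \sum_{a\geq0}
(2\pi i\,r_j)^a\,\ch_a(\cO_{\cZ_j})\,.
\end{equation}
So the first term of $\xi_{\mathbf{r}}$ is universal by Lemmas \ref{taut}
and \ref{Uuniv}. The second term is universal by \eqref{gammasym} and
Proposition \ref{FMuniv}.

For $S_N$, the class $\xi_{\mathbf{r}}$ is determined by its restrictions
to the origins of the components of $S_N^l$. At each origin,
$E_{\mathbf{r}}$ restricts to an equivariant class on $\Hilb^n(S_N)$, and
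restriction commutes with $\FM$. So $\xi_{\mathbf{r}}=0$ by \eqref{key}.
Lemma \ref{test} now gives $\xi_{\mathbf{r}}=0$ for every projective
surface.

Let $S$ be projective. The Chern character identifies
$K^*(\Hilb^n(S))\otimes\CC$ with $H^*(\Hilb^n(S))$. Define a linear map on
cohomology by
$$\Xi(a)=\mathsf{U}(\Gamma_{\Hilb}\cdot a)
-\Gamma_{\Sym}\cdot\Ch\big(\FM(\Ch^{-1}a)\big)\,.$$
Under the K\"unneth isomorphism, the transformation $\FM$ relative to $S^l$
is $\FM\otimes\id$. Hence
$$(\Xi\otimes\id)\,\Ch(E_{\mathbf{r}})=\xi_{\mathbf{r}}=0\,.$$
By \eqref{adams}, the left side is a polynomial in $r_1,\ldots,r_l$. As it
vanishes for all positive integers, its coefficients vanish:
$$(\Xi\otimes\id)
\big(\ch_{a_1}(\cO_{\cZ_1})\cdots\ch_{a_l}(\cO_{\cZ_l})\big)=0\,.$$
So $\Xi$ annihilates all products of K\"unneth components of the classes
$\ch_a(\cO_\cZ)$. By the theorem of Li, Qin, and Wang \cite{lqw}, these
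components generate the ring $H^*(\Hilb^n(S))$. We conclude that $\Xi=0$.

Equation \eqref{key} therefore holds for all $E\in K^*(\Hilb^n(S))$.
Applying $z^{\,n-\deg/2}z^{c_1}$ and Lemma \ref{Uuniv}, we obtain
$$\mathsf{U}(z)\,\Psi^{\Hilb}(E)=\Psi^{\Sym}(\FM(E))\,,$$
so the square commutes. Since $\mathsf{S}^{\Sym}(0)=\id$, we have also
proven \eqref{flat} at $\tau=0$.

On each side, the first equation of \eqref{qde} gives
$\mathsf{S}(\tau)=\mathsf{R}(\tau)\mathsf{S}(0)$, where the Taylor
coefficients of $\mathsf{R}$ are fixed polynomials in $z^{-1}$ and the
primary invariants with at least three insertions. On $\Hilb^n(S)$, they
are rational in $q$ and regular at $-1$. By \eqref{nesterov},
\begin{equation}\label{Rmatch}
\mathsf{C}\,\mathsf{R}^{\Hilb}(-1,\tau)
=\mathsf{R}^{\Sym}(\mathsf{C}\tau)\,\mathsf{C}\,.
\end{equation}
Equation \eqref{flat} follows for all $\tau$. \qed

\subsection{Proof of Theorem \ref{full}}
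Let $\mathsf{S}$ and $\star$ now refer to the full genus $0$ theories.
Under the hypothesis, \eqref{Rmatch} holds coefficient by coefficient in
$Q$. We may therefore set $\tau=0$.

Choose an ample class $\omega$ on $S$. Let $h$ be the induced divisor class
on either resolution, pulled back from $S^n/\Sigma_n$. Multiplication by
$h$ commutes with $\mathsf{C}$. The degree of $h$ on a curve is
$\omega\cdot\beta$, which is positive unless $\beta=0$. With
$\partial_\omega Q^\beta=(\omega\cdot\beta)Q^\beta$, the divisor equation
gives
\begin{equation}\label{novikov}
z\,\partial_\omega\mathsf{S}=-h\star\mathsf{S}+\mathsf{S}\,h\,,
\qquad (h\star)\big|_{Q=0}=h\,.
\end{equation}
In particular, $\mathsf{S}|_{Q=0}$ commutes with $h$. Write
$$\mathsf{S}=\Big(\sum_\beta Q^\beta\,\mathsf{P}_\beta\Big)\,
\mathsf{S}|_{Q=0}\,,\qquad \mathsf{P}_0=\id\,.$$
Then \eqref{novikov} becomes
$$\big(z\,(\omega\cdot\beta)+\mathrm{ad}\,h\big)\,\mathsf{P}_\beta
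=-\sum_{\beta'\neq0}(h\star)_{\beta'}\,\mathsf{P}_{\beta-\beta'}\,.$$
The sum is finite, and $\mathrm{ad}\,h$ is nilpotent. By induction on
$\omega\cdot\beta$, each $\mathsf{P}_\beta$ is a polynomial in $z^{-1}$ and
the three-point invariants, given by the same formula on both sides. So
$\mathsf{P}_\beta^{\Hilb}$ is rational in $q$ and regular at $-1$, and
$$\mathsf{C}\,\mathsf{P}^{\Hilb}_\beta(-1)
=\mathsf{P}^{\Sym}_\beta\,\mathsf{C}\,.$$
The operator $\mathsf{S}|_{Q=0}$ is the fundamental solution of the
exceptional theory, so Theorem \ref{main} completes the proof. \qed

\end{document}
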